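\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Entire solutions from foliated cones]{Foliated cones generate entire solutions for every elliptic integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Psi$ be an elliptic integrand on $\R^{n+1}$. Suppose that its restriction to $\R^n$ has a minimizing cone with an isolated singularity, whose sides are foliated by minimizers that approach it at the slow rate. We prove that the equation of minimal surface type for $\Psi$ has an entire solution with this foliation as its profile at infinity. No symmetry is assumed, and $\Psi$ is arbitrary away from $\R^n$. This proves the existence conjecture of Mooney and Yang for all Lawson cones and all smooth elliptic extensions, including the predicted gradient growth. It also shows that for each $n\geq4$ the Bernstein theorem fails on an open set of integrands.
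\end{abstract}
\maketitle

\section{Introduction}
By the work of Fleming \cite{F} and De Giorgi \cite{DeG}, a nonlinear entire solution of the minimal surface equation in $\R^n$ gives rise to a singular area-minimizing cone in $\R^n$. Passing from a cone to a solution is harder. Bombieri-De Giorgi-Giusti did this for the Simons cone \cite{BDG}. Simon later did it for a large class of strictly minimizing cones, under further hypotheses on the link \cite{Si1}.

We study this passage for the functionals $A_\Psi(\Gamma)=\int_\Gamma\Psi(\bn)$, where $\bn$ is the unit normal of an oriented hypersurface $\Gamma\subset\R^{n+1}$. Throughout, an \emph{elliptic integrand} $\Psi$ is one-homogeneous, positive and smooth away from the origin, with $D^2\Psi(\bn)$ positive definite on $\bn^\perp$. It need not be even. The graph of $u$, oriented upward, is critical for $A_\Psi$ when
\begin{equation}\label{Eq}
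\sum_{i,j=1}^n\Psi_{ij}(-\nabla u,1)\,u_{ij}=0 .
\end{equation}
We call $\Psi$ an \emph{extension} of the integrand $\Phi=\Psi(\cdot,0)$ on $\R^n$.

Entire solutions of (\ref{Eq}) are linear when $n\leq3$ (\cite{J}, \cite{Si2}). Singular $A_\Phi$-minimizing cones in $\R^4$ were found by Morgan \cite{Mor}. Mooney and Yang \cite{MY1} showed that each cone $C_{kl}$ over $\mathbb S^k\times\mathbb S^l$, $k,l\geq1$, minimizes suitable functionals $A_\Phi$, by foliating its sides with minimizers. They conjectured \cite[Conjecture 3.1]{MY1} that each of their integrands has \emph{some} extension with an entire solution asymptotic to $C_{kl}\times\R$, whose gradient grows at the rate at which the leaves decay. Nonlinear entire solutions are known for $n=6$ by \cite{M} and for $n=4$ by \cite{MY2}, which completed the anisotropic Bernstein problem. In both papers the cone is symmetric and $\Psi$ is designed for the construction. Recently Yang \cite{Y} proved the other conjecture of \cite{MY1}: for fixed $\Psi$, the gradient of a nonlinear entire solution grows at least like a positive power. This leaves the following question.

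\begin{quest}\label{Q}
Does a singular $A_\Phi$-minimizing cone by itself force (\ref{Eq}) to have a nonlinear entire solution, whatever the extension $\Psi$?
\end{quest}

We show that it does, for cones with a foliation of the kind found in \cite{MY1}.

\begin{defn}\label{Def}
Let $\cC\subset\R^n$ be a cone with smooth connected link and sides $E^\pm$. Suppose that $\cC$ is critical for $A_\Phi$ when oriented by the outer normal $\nu$ of $E^+$. We say that $\cC$ is \emph{strictly foliated with rate $\mu$} if $0<\mu<\frac{n-3}2$, the cone has a positive Jacobi field $\varphi$ that is homogeneous of degree $-\mu$, and there are smooth hypersurfaces $H^\pm\subset E^\pm$ such that:
\begin{enumerate}
\item each ray from the origin in $E^\pm$ meets $H^\pm$ exactly once, transversally;
\item outside a compact set, $H^\pm$ is a normal graph over $\cC$ with height $(1+o(1))\varphi$ and slope $o(1)$;
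\item $H^\pm$ is critical for $A_\Phi$, with the orientation inherited from $\cC$.
\end{enumerate}
The \emph{profile} of the foliation is the function $\lambda$, homogeneous of degree $1+\mu$, that equals $\pm1$ on $H^\pm$ and $0$ on $\cC$.
\end{defn}

Such a cone is minimizing. For area, the definition holds for the regular cones that are strictly minimizing and strictly stable in the sense of Hardt-Simon \cite{HS}. Our main result is:

\begin{thm}\label{Main}
Let $\cC$ be strictly foliated for $\Phi$, with rate $\mu$ and profile $\lambda$. For every extension $\Psi$ of $\Phi$ there is a smooth solution $u$ of (\ref{Eq}) on $\R^n$ such that
$$u(x)=\lambda(x)+o(|x|^{1+\mu})\quad\text{as }|x|\to\infty,$$
and, for some $C>0$ and all $R\geq1$,
$$C^{-1}R^\mu\leq\sup_{B_R}|\nabla u|\leq CR^\mu .$$
The blow-downs of the graph of $u$ converge to $\cC\times\R$.
\end{thm}

\begin{cor}\label{Conj}
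Conjecture 3.1 of \cite{MY1} is true for all $k,l\geq1$. Moreover, its conclusion holds for every smooth elliptic extension.
\end{cor}

Since the theorem uses no special structure, it also shows that nonlinear entire solutions persist when the integrand is perturbed.

\begin{thm}\label{Open}
For each $n\geq4$, the set of elliptic integrands on $\R^{n+1}$ for which (\ref{Eq}) has a nonlinear entire solution has nonempty interior in $C^\infty(\mathbb S^n)$.
\end{thm}

\begin{rem}
The constructions in \cite{BDG} and \cite{MY2} trap a solution between a subsolution and a supersolution that vanish on the cone, and they use a symmetry that exchanges its sides. Without such a symmetry the zero level set is not confined. At scale $R$ one expects the nonlinear terms to displace it by $R^{1-2\mu}$. When $\mu<1/2$, which is always the case for $n=4$, this displacement grows. It also excites sign-changing Jacobi fields, which the maximum principle does not control.
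\end{rem}

Section \ref{MainSection} contains the proof of Theorem \ref{Main}. We solve Dirichlet problems on large balls and follow the solutions inward, one scale at a time. At each scale the graph is approximated by a Jacobi field on $\cC\times\R$. Finitely many modes could carry the graph away from the cylinder, and we cancel them at all scales at once by choosing the boundary data with Brouwer's theorem. Near the singular axis we use a height bound of Jenkins-Serrin type \cite{JS}, proved by calibration. Fixing finitely many Jacobi modes by a fixed point argument goes back to \cite{CHS} and \cite{Si1}. The use of leaves to prevent concentration on the axis is in the spirit of \cite{Sz} and \cite{ES}. We use neither a monotonicity formula nor separation of variables, as neither is available for general $\Psi$. Corollary \ref{Conj} and Theorem \ref{Open} are proved in Section \ref{Applications}. Section \ref{Discussion} describes what remains open.

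\section{Proof of Theorem \ref{Main}}\label{MainSection}

\subsection{Notation}
We write points as $(x,t)\in\R^n\times\R$, and we set
$$r=|x|,\qquad Q_s(t_0)=B_s\times(t_0-s,t_0+s),\qquad Q_s=Q_s(0),\qquad \Sigma=(\cC\setminus\{0\})\times\R .$$
The supremum norm on $\Sigma\cap Q_s$ is $\|\cdot\|_s$. Constants $c,C>0$ depend only on $\Psi$, the foliation, and the exponents fixed below.

Extend $\nu$ off $\cC$ as $-\nabla\lambda/|\nabla\lambda|$. This field is continuous on $\R^n\setminus\{0\}$. For $x$ in a conical neighborhood of $\cC$, let $\pi(x)$ be the nearest point of $\cC\cap\partial B_{|x|}$. Let $q(x)$ be the distance from $x$ to $\pi(x)$ along this sphere, taken positive in $E^+$ and negative in $E^-$, divided by $\varphi(\pi(x))$. By Definition \ref{Def},
\begin{equation}\label{lq}
\lambda(x)/q(x)\to1\quad\text{as }x/|x|\to\cC .
\end{equation}
After shrinking the neighborhood, we extend $q$ to a smooth function on $\R^n\setminus\{0\}$, homogeneous of degree $1+\mu$, with $c\leq\lambda/q\leq C$ off $\cC$. A function $z$ on $\Sigma$ is extended to nearby points as $z(\pi(x),t)$. Its \emph{graph} is the hypersurface $\{q=z\}$, oriented as the boundary of $\{q>z\}$.

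Let $u$ solve (\ref{Eq}), with graph $\Gamma$ and subgraph $F=\{t<u(x)\}$. We say that $\Gamma$ \emph{lies between $a^-$ and $a^+$} in $B\times(t_1,t_2)$ if
$$u\geq t_2\ \text{ on }B\cap\{\lambda>a^+\},\qquad u\leq t_1\ \text{ on }B\cap\{\lambda<a^-\}.$$
When $a^\pm=\pm m$ we say that $\Gamma$ is \emph{$m$-close}. These conditions are closed under uniform convergence of $u$.

We use two classical facts.
\begin{itemize}
\item[(D)] On a ball, (\ref{Eq}) has a unique smooth solution with given smooth boundary values. This follows from the bounded slope condition \cite[Chapter 11]{GT}. By the maximum principle, the solution depends continuously on its boundary values in the supremum norm.
\item[(R)] If $A_\Psi$-minimizing sets converge in $L^1_{loc}$ to a set with smooth boundary, then their boundaries converge locally smoothly, as single graphs (\cite{ASS}, \cite{DPM}).
\end{itemize}
Subgraphs of solutions are minimizing, since they are calibrated by $D\Psi(-\nabla u,1)$.

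\subsection{Jacobi Fields on the Cylinder}
The Jacobi operator of $\Sigma$ is $L=\operatorname{div}(A\nabla\,\cdot\,)+\operatorname{tr}(A\,II^2)$, where $A$ is the restriction of $D^2\Psi(\nu,0)$ to $T\Sigma$. On functions independent of $t$ it is the Jacobi operator of $\cC$ for $\Phi$. Put
$$\cL h=\varphi^{-1}L(\varphi h)=\varphi^{-2}\operatorname{div}(\varphi^2A\nabla h).$$
This operator is uniformly elliptic and has no zeroth order term. It commutes with translations in $t$ and is homogeneous under dilations. Its first order coefficients are $O(1/r)$.

Define operators on the link by $L_\gamma f=r^{\gamma+2}L(r^{-\gamma}f)$. Green's formula on an annulus shows that the adjoint of $L_\gamma$ is $L_{n-3-\gamma}$. Since $L_\mu$ annihilates a positive function, its principal eigenvalue is zero, so its adjoint also annihilates a positive function. Hence $\cL h_*=0$ for some $h_*(x)>0$ that is homogeneous of degree $-\sigma$, where $\sigma=n-3-2\mu>0$. We have
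$$\cL h_*^b=b(b-1)h_*^{b-2}A\nabla h_*\cdot\nabla h_*,\qquad |\nabla h_*|\geq\sigma h_*/r .$$
Fix $\eps=\frac12\min\{\sigma,1\}$, and let $G=h_*^{\eps/\sigma}$ and $N=h_*^{-1/(2\sigma)}$. These positive functions are homogeneous of degrees $-\eps$ and $1/2$, and
\begin{equation}\label{GN}
\cL G\leq-c\,r^{-2-\eps},\qquad \cL N\geq c\,r^{-3/2}.
\end{equation}
By subtracting small multiples of $G$, we see that subsolutions that are bounded above obey the maximum principle in $\Sigma\cap Q_s$ with no condition on the axis. By exhaustion, the Dirichlet problem for $\cL$ in $\Sigma\cap Q_s$ with bounded continuous data has a unique bounded solution.

\begin{lem}\label{Linear}
\begin{enumerate}
\item If $h$ is bounded and $\cL h=0$ in $Q_2$, then
$$\sup_{Q_1}h\leq C\sup_{Q_2}r^\eps h_+,\qquad \|\partial_th\|_1\leq C\|h\|_2 .$$
\item There are $\beta_*>1$, a finite-dimensional space $V$ of solutions on all of $\Sigma$, and a linear map $\Pi$ from bounded solutions in any $Q_s$ to $V$, with the following properties. The map $\Pi$ is the identity on $V$, and $\Pi h$ is unchanged if $h$ is restricted to a smaller cylinder. If $s'\leq s$ are powers of $2$, $P\in V$ and $\beta_1>1$, then
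\begin{gather*}
\|\Pi h\|_s\leq C\|h\|_s,\qquad \|h-\Pi h\|_{s'}\leq C(s'/s)^{\beta_*}\|h\|_s,\\
\|P\|_s\leq C(\beta_1)(s/s')^{\beta_1}\|P\|_{s'}.
\end{gather*}
\item Each $P\in V$ has the form $\tau(P)\,t+p(x)$, with $|\tau(P)|\leq C\|P\|_s/s$. Some $P_*\in V$ has $\tau(P_*)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume $r^\eps h\leq1$, and fix $|t_0|<1$. On $\{r<3/2,\ |t-t_0|<1\}$, (\ref{GN}) gives
$$\cL\big((t-t_0)^2G\big)\leq-c(t-t_0)^2r^{-2-\eps}+C|t-t_0|r^{-1-\eps}+Cr^{-\eps}\leq Cr^{-3/2}.$$
Choose $K_1,K_2,K_3$ large, in this order. Then $K_1(t-t_0)^2G-K_2N+K_3$ is a supersolution that exceeds $h$ on the boundary. Thus $h\leq K_3$ at $t=t_0$, which is the first estimate.

Next suppose $0\leq h\leq1$ in $Q_4$. Replacing $h$ by $1-h$ if necessary, we may assume $h\geq1/2$ at a fixed point of $\Sigma\cap Q_1$. The link is connected, so Harnack's inequality gives $h\geq c_\delta>0$ on $Q_2\cap\{r\geq\delta\}$. The first estimate, applied to $c_\delta-h$, gives $c_\delta-h\leq C\delta^\eps c_\delta$ in $Q_1$. For $\delta$ small this reduces the oscillation of $h$ by a fixed factor. Scaling, translation in $t$ and interior estimates now give a $C^\alpha$ estimate up to the axis, for some $\alpha>0$. Applying it finitely many times to difference quotients in $t$ proves the second estimate.

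(2) The operator $Th=h(\cdot/2)$ acts on the Banach space of bounded solutions in $Q_1$. It is compact by the $C^\alpha$ estimate. Let $\Pi$ be the Riesz projection associated with the eigenvalues of modulus at least $1/2$, and let $V$ be its range. On $V$ the operator $T$ is invertible, and $T^{-1}$ has spectral radius at most $2$. On $\ker\Pi$ the spectral radius of $T$ is less than $2^{-\beta_*}$ for some $\beta_*>1$. Each $P\in V$ extends to $\Sigma$ by the formula $P=(T^{-j}P)(2^{-j}\,\cdot)$. We define $\Pi$ on other cylinders by dyadic rescaling, which is consistent because $\Pi$ commutes with $T$. The three estimates follow.

(3) Take $\beta_1<1+\alpha$. Then $\partial_tP$ is a solution on $\Sigma$ with growth $s^{\beta_1-1}$, so it is constant by the $C^\alpha$ estimate. The bound on $\tau(P)$ follows from (1). The function $\cL t$ is independent of $t$ and is $O(1/r)$. Using $N$ as a barrier, we can therefore solve $\cL p=-\cL t$ on $\cC\cap B_1$ with $p$ bounded. Let $h=t+p$ and $P_*=\Pi h$. The constant $\partial_t(h-P_*)$ is $O(s^{\beta_*-1})$ on $Q_s$ as $s\to0$, so it vanishes.
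\end{proof}

\subsection{A Height Bound}
The next lemma carries information from the boundary of a tube to its interior.

\begin{lem}\label{Tube}
For each $\eta>0$ there is $\Lambda(\eta)$ with the following property. Let $u$ be a smooth solution of (\ref{Eq}) on $\overline{B_s}$, and let $a,t_0\in\R$. If $u\leq t_0$ on $\partial B_s\cap\{\lambda\leq a\}$, then
$$u\leq t_0+\Lambda(\eta)s\quad\text{on }B_s\cap\{\lambda\leq a-\eta s^{1+\mu}\}.$$
Likewise, if $u\geq t_0$ on $\partial B_s\cap\{\lambda\geq a\}$, then $u\geq t_0-\Lambda(\eta)s$ on $B_s\cap\{\lambda\geq a+\eta s^{1+\mu}\}$.
\end{lem}

\begin{proof}
We prove the first statement with $s=1$ and $t_0=0$. If it fails, there are $u_j$, $a_j$ and $x_j\in B_1$ with $\lambda(x_j)\leq a_j-\eta$ and $u_j(x_j)>j+1$. Lowering $a_j$ if necessary and passing to a subsequence, we may assume $a_j\to a\in\R$. Set
$$D_j=\{(x,t):x\in B_1,\ \lambda(x)<a_j,\ 0<t<u_j(x)\}.$$
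Up to a null set, the boundary of $D_j$ in $\{t>0\}$ consists of a piece $\Gamma_j$ of the graph of $u_j$, and a piece of $\{\lambda=a_j\}\times\R$ with outer normal $-(\nu,0)$.

The fields $Z_j=D\Psi(-\nabla u_j,1)$ and $Y=D\Psi(\nu,0)$ are bounded and divergence free. For $Y$ this holds because the leaves are critical, $Y$ is continuous across $\Sigma$, and the axis is $\mathcal H^n$-null. By ellipticity,
$$(Z_j-Y)\cdot\bn\geq c|\bn-(\nu,0)|^2\ \text{ on }\Gamma_j,\qquad (Y-Z_j)\cdot(\nu,0)\geq0 .$$
Apply the divergence theorem to $Z_j-Y$ on $D_j$. The face $\{t=0\}$ contributes at most $C$, so
$$\int_{\Gamma_j}|\bn-(\nu,0)|^2\leq C .$$
Hence the integral over some slab $\{t_j<t<t_j+1\}$, with $0\leq t_j\leq j$, is at most $C/j$. Translate this slab to $\{0<t<1\}$, and let $\chi$ be a weak limit of the characteristic functions of the translated sets.

Testing $\operatorname{div}Z_j=0$ against cutoff functions on $D_j$ bounds the area of $\Gamma_j$ on compact subsets of $\{\lambda<a\}\times\R$. So, by the Cauchy-Schwarz inequality, $\int\chi\operatorname{div}X=0$ for every smooth field $X$ that is orthogonal to $(\nu,0)$ and compactly supported in $(\{\lambda<a\}\setminus\cC)\times(0,1)$. Thus $\chi$ is locally constant along almost every leaf there. No leaf has a compact component, and $\chi=0$ for $|x|>1$. We conclude that $\chi=0$ almost everywhere on $\{\lambda<a\}\times(0,1)$.

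On the other hand, let $v(\varrho)>0$ be the volume of $D_j$ in the ball of radius $\varrho$ about $(x_j,t_j+\frac12)$. For $\varrho\leq\varrho_0(\eta)$ this ball lies in the slab and in $\{\lambda<a_j-\eta/2\}$. The divergence theorem for $Z_j$ bounds the area of $\Gamma_j$ in the ball by $Cv'(\varrho)$. The isoperimetric inequality then gives $v^{n/(n+1)}\leq Cv'$, and so $v(\varrho_0)\geq c\varrho_0^{n+1}$. This contradicts $\chi=0$.

The second statement follows in the same way, using the set $\{\lambda>a_j,\ u_j<t<0\}$.
\end{proof}

\subsection{Linear Approximation}
Given $m>0$, we write $\rho=m^{1/(1+\mu)}$. This is the size of the core of the leaves $\{\lambda=\pm m\}$. Suppose that $r^j|\nabla^jz|\leq Cm$ for $j\leq2$. Then the graph of $z$ makes an angle $O((\rho/r)^{1+\mu})$ with $\Sigma$. Where $r/\rho$ is large, its anisotropic mean curvature is a nonzero multiple of a quasilinear elliptic expression $\cM z$. Scaling and Taylor expansion give
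\begin{equation}\label{Taylor}
|\cM z-\cL z|\leq Cm(\rho/r)^{1+\mu}r^{-2}.
\end{equation}
Similarly, the linearization of $\cM$ at $z$ is $\cL+\mathcal E$, where
\begin{equation}\label{LinErr}
|\mathcal Ef|\leq C(\rho/r)^{1+\mu}\big(|\nabla^2f|+r^{-1}|\nabla f|+r^{-2}|f|\big).
\end{equation}

\begin{lem}\label{Approx}
There is $K$ such that the following hold whenever $\Gamma$ is $m$-close in $Q_{4s}$ and $2K\rho<s$.
\begin{enumerate}
\item In $Q_{3s}\cap\{r\geq K\rho\}$, $\Gamma$ is the graph of a function $q_\Gamma$, with $F$ on the side $\{q>q_\Gamma\}$, and $r^j|\nabla^jq_\Gamma|\leq Cm$ for $j\leq2$.
\item There is a solution of $\cL h=0$ in $Q_{2s}$ with
$$|h|\leq Cm,\qquad |h-q_\Gamma|\leq Cm(\rho/r)^\eps\quad\text{for }r\geq K\rho .$$
For fixed $m$ and $s$, it depends continuously on $u$ in the supremum norms.
\item Given $\eta>0$, if $\rho/s$ is small enough, then $\Gamma$ lies between $\inf_{Q_s}h-\eta m$ and $\sup_{Q_s}h+\eta m$ in $Q_{s/2}$.
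\end{enumerate}
\end{lem}

\begin{proof}
(1) Rescale by $1/r$ near a point of $\Sigma$ with $r\geq K\rho$. Then $F$ is within $O(K^{-1-\mu})$ of $E^+\times\R$. For $K$ large, (R) shows that $\Gamma$ is a small smooth graph there. Schauder estimates give the derivative bounds.

(2) Let $f$ be $q_\Gamma$ multiplied by a fixed cutoff function of $r/(K\rho)$, which vanishes for $r\leq K\rho$ and equals $1$ for $r\geq2K\rho$. By (\ref{Taylor}), $|\cL f|\leq Cm\rho^\eps r^{-2-\eps}$. Let $h$ be the bounded solution in $Q_{2s}$ with the boundary values of $f$. Comparison with $Cm\rho^\eps G$ gives the estimate. Under uniform convergence of $u$ the functions $f$ converge uniformly by (1), and hence so do the functions $h$.

(3) Let $a=\sup_{Q_s}h$. By (2) and (\ref{lq}) we can choose $K'(\eta)$ so that, for $r\geq K'\rho$, we have $|q_\Gamma-h|\leq\eta m/4$, and also $|\lambda-q|\leq\eta m/4$ wherever $|\lambda|\leq m$. It follows that $u(x)\geq s$ whenever $K'\rho\leq|x|<s$ and $\lambda(x)\geq a+\frac34\eta m$. Lemma \ref{Tube} on $B_{K'\rho}$ now gives $u\geq s-C(\eta)\rho\geq s/2$ on $B_{K'\rho}\cap\{\lambda\geq a+\eta m\}$. The other bound is proved in the same way.
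\end{proof}

\subsection{The Dirichlet Problems}
Fix $\beta\in(1,1+\mu)$ so close to $1$ that
$$\kappa:=1-\beta+\eps\Big(1-\frac\beta{1+\mu}\Big)>0 .$$
With this choice,
\begin{equation}\label{kappa}
m(\rho/r)^\eps=s^{1-\kappa}(s/r)^\eps\qquad\text{when }m=s^\beta .
\end{equation}
Then fix exponents satisfying
$$\max\Big\{1-\frac\kappa2,\ \frac\beta{1+\mu}\Big\}<\theta<\theta'<1,\qquad 1<\beta_1<\beta_2<\beta,\qquad \beta_1\theta'<1 .$$
Let $s_k=8^k$, with $k$ always large. We consider the condition
\begin{equation*}
\Gamma\text{ is }s_k^\beta\text{-close in }Q_{4s_k}.\tag{$\mathrm C_k$}
\end{equation*}
When it holds, let $h_k$ be the function given by Lemma \ref{Approx} with $s=s_k$ and $m=s_k^\beta$. Suppose that $(\mathrm C_k)$ and $(\mathrm C_{k+1})$ both hold. By (\ref{kappa}), $|h_k-h_{k+1}|\leq Cs_k^{1-\kappa}(s_k/r)^\eps$ in $Q_{2s_k}$. Near the axis this inequality follows simply from $|h_k|+|h_{k+1}|\leq Cs_k^\beta$. Lemma \ref{Linear}(1) then gives
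\begin{equation}\label{Step}
\|h_k-h_{k+1}\|_{s_k}\leq Cs_k^{1-\kappa}.
\end{equation}

\begin{lem}\label{Outer}
Let $k$ be large, $R=8s_k$ and $M=R^{\beta_2}$. For each $P=\tau t+p\in V$ with $\frac12\leq\tau\leq\frac32$ and $\|p\|_{2R}\leq M$, there is a smooth solution $u_P$ of (\ref{Eq}) on $\overline{B_R}$. It depends continuously on $P$, satisfies $(\mathrm C_k)$, and has
$$\|h_k-P\|_{s_k}\leq Cs_k^{1-\kappa}.$$
\end{lem}

\begin{proof}
Let $\tilde p$ be $p\circ\pi$ multiplied by a fixed zero-homogeneous cutoff that equals $1$ near $\cC$. Choose a smooth, strictly increasing function $\Theta$ with $\Theta(y)=y$ for $|y|\leq M$ and
$$|\Theta(y)|\geq2M+\Lambda(M/R^{1+\mu})R\qquad\text{for }|y|\geq2M .$$
Let $u_P$ be the solution with boundary values $\Theta((q-\tilde p)/\tau)$. It depends continuously on $P$ by (D). By Lemma \ref{Tube}, its graph $\Gamma$ is $CM$-close in $B_R\times(-2M,2M)$. Since $CM\leq m:=s_k^\beta$, condition $(\mathrm C_k)$ holds. Note that $q=P$ on $\partial\Gamma\cap\{|t|\leq M\}$.

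Choose $K_1$ so that $K_1-R^{-1/2}N\geq1$ for $r\leq R$, and let
$$W=\frac{\cosh(bt/R)}{\cosh(bM/R)}\,\big(K_1-R^{-1/2}N\big).$$
For $r\leq R$, the function $\cL W$ is at most a positive multiple of $-c\,r^{-3/2}R^{-1/2}+Cb/(rR)$. So $\cL W\leq0$ for a small fixed $b>0$. On the region $U=\{K'\rho\leq r\leq R,\ |t|\leq M\}$ define
$$z=P+C'm\big((K'\rho)^\eps G+W\big).$$
We fix $C'$, independently of $K'$, so that $q\leq z$ on $\Gamma\cap\partial U$. We have $r^j|\nabla^jz|\leq Cm$ for $j\leq2$, and $\cL z\leq-cm(K'\rho/r)^\eps r^{-2}$. By (\ref{Taylor}), for $K'$ large we have $\cM(z+\gamma)<0$ in $U$ for all constants $0\leq\gamma\leq Cm$.

Suppose that $q-z$ has a positive maximum $\gamma$ on $\Gamma\cap U$. It is attained at an interior point, where $\Gamma$ touches the graph of $z+\gamma$. The two orientations agree there, because the region $\{q>z+\gamma\}$ misses $\Gamma$ and connects to $\{\lambda>m\}$, so that it lies in $F$. Ellipticity gives $\cM(z+\gamma)\geq0$ at this point, a contradiction. Thus $q\leq z$ on $\Gamma\cap U$. The corresponding lower bound is proved in the same way.

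On $\{|t|\leq R\}$ the function $W$ is smaller than any power of $1/R$. Therefore $|h_k-P|\leq Cm(\rho/r)^\eps$ in $Q_{2s_k}$. The conclusion follows from (\ref{kappa}) and Lemma \ref{Linear}(1).
\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Let $k_0$ be large and fixed, and let $k_1>k_0$. No estimate below depends on $k_1$.

\smallskip
\emph{Step 1: Choice of the boundary data.}
Let $C_*$ be a constant fixed below, and define
$$\mathcal B_k=\{e\in V:\|e\|_{s_k}\leq C_*s_k^{1-\kappa}\},\qquad \mathcal B=\prod_{k=k_0}^{k_1}\mathcal B_k .$$
For $e=(e_k)\in\mathcal B$ and $k_0\leq k\leq k_1+1$, let
$$P_k=P_*-\sum_{k_0\leq j<k}e_j,\qquad \tau_k=\tau(P_k).$$
By Lemma \ref{Linear},
\begin{equation}\label{Pk}
\|P_k\|_{2s_k}\leq C(C_*)s_k^{\beta_1},\qquad |\tau_{k+1}-\tau_k|\leq C(C_*)s_k^{-\kappa}.
\end{equation}
If $k_0$ is large depending on $C_*$, then $\tau_k\in[\frac12,\frac32]$ for all $k$, and Lemma \ref{Outer} applies to $P=P_{k_1+1}$ with $k=k_1$. Let $u=u_P$, and set $h_{k_1+1}=P$.

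Let $\mathcal A_k\subset\mathcal B$ be the closed set on which $(\mathrm C_j)$ holds for all $k\leq j\leq k_1$. On $\mathcal A_k$ the map
$$\mathcal T_k(e)=\Pi(h_k-h_{k+1})$$
is continuous. By (\ref{Step}) and Lemma \ref{Outer}, $\|\mathcal T_k(e)\|_{s_k}\leq Cs_k^{1-\kappa}$, with a constant that does not depend on $C_*$. We take $C_*$ to be this constant. By Tietze's theorem and a radial retraction, $\mathcal T_k$ extends to a continuous map $\mathcal B\to\mathcal B_k$. Brouwer's theorem gives a fixed point $e$ of $(\mathcal T_k)_k$.

We claim that $e\in\mathcal A_{k_0}$. Lemma \ref{Outer} gives $e\in\mathcal A_{k_1}$. Suppose $e\in\mathcal A_k$. Then $e_j=\Pi(h_j-h_{j+1})$ for all $j\geq k$, and hence $\Pi h_k=P_k$. Moreover,
\begin{equation}\label{Remainder}
\|h_k-P_k\|_{s_k}\leq\sum_{j\geq k}\|(I-\Pi)(h_j-h_{j+1})\|_{s_k}\leq C\sum_{j\geq k}\Big(\frac{s_k}{s_j}\Big)^{\beta_*}s_j^{1-\kappa}\leq Cs_k^{1-\kappa}.
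\end{equation}
So $\|h_k\|_{s_k}\leq Cs_k^{\beta_1}=o(s_k^\beta)$. Lemma \ref{Approx}(3) with $\eta=\frac12\,8^{-\beta}$ now gives $(\mathrm C_{k-1})$. The claim follows by induction, and (\ref{Remainder}) holds for all $k_0\leq k\leq k_1$.

From here on $s=s_k$ with $k_0\leq k\leq k_1$. The notation $o(\cdot)$ refers to $s\to\infty$, uniformly in $k_1$. By Lemma \ref{Approx}(2), (\ref{kappa}) and (\ref{Remainder}),
\begin{equation}\label{Off}
|q_\Gamma-P_k|\leq Cs^{1-\kappa}(s/r)^\eps\qquad\text{in }Q_s\cap\{r\geq s^\theta/2\}.
\end{equation}

\smallskip
\emph{Step 2: The graph near the axis.}
Let $s/16\leq|t_0|\leq s/2$ and $\ell=s^{(\theta+\theta')/2}$. We claim that
\begin{equation}\label{Axis}
\Gamma\text{ lies between }\tau_kt_0-o(s)\text{ and }\tau_kt_0+o(s)\text{ in }Q_\ell(t_0).
\end{equation}
Split the sum defining $P_k$ according to whether $s_j\geq r$ or $s_j<r$. This gives $|P_k(x,0)|\leq C(s^{1-\kappa}+r^{\beta_1})$ for $1\leq r\leq s$. Together with (\ref{Off}) and our choice of exponents, it shows that
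\begin{equation}\label{Off2}
q_\Gamma=\tau_kt_0+o(s)\qquad\text{in }Q_{2s^{\theta'}}(t_0)\cap\{r\geq s^\theta\}.
\end{equation}

Let $\ell_i=8^{-i}s^{\theta'}$. Suppose that $\ell_i\geq2\ell$ and that $\Gamma$ is $m_i$-close in $Q_{4\ell_i}(t_0)$, where $s\leq m_i\leq s^\beta$. This holds for $i=0$ with $m_0=s^\beta$. Let $h$ be the function given by Lemma \ref{Approx} in this cylinder. Since $m_i^{1/(1+\mu)}=o(s^\theta)$, (\ref{Off2}) gives
$$|h-\tau_kt_0|\leq o(s)+Cm_i(s^\theta/r)^\eps\qquad\text{in }Q_{2\ell_i}(t_0).$$
By Lemma \ref{Linear}(1), $|h-\tau_kt_0|=o(m_i)$ in $Q_{\ell_i}(t_0)$. By Lemma \ref{Approx}(3), $\Gamma$ lies between $\tau_kt_0\mp o(m_i)$ in $Q_{4\ell_{i+1}}(t_0)$. As $|\tau_kt_0|\leq\frac34s$, we may take $m_{i+1}=s+o(m_i)$. At least $c\log s$ steps are available, so $m_i\leq2s$ at the last one. This proves (\ref{Axis}).

Given $x$, apply (\ref{Axis}) with $|t_0|$ a large multiple of $(1+|x|)^{1+\mu}$. We obtain
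\begin{equation}\label{Height}
|u(x)|\leq C(1+|x|)^{1+\mu}\qquad\text{for }|x|\leq c\,s_{k_1}^{1/(1+\mu)},
\end{equation}
where the constants may now depend on $k_0$.

\smallskip
\emph{Step 3: The gradient.}
We claim that
\begin{equation}\label{Grad}
|\nabla u(x)|\leq C|x|^\mu\qquad\text{whenever }s/16\leq\max\{|x|,|u(x)|\}\leq s/2 .
\end{equation}
Where $q_\Gamma$ is defined, let $g=\partial_tq_\Gamma$. Differentiating the identity $q(x)=q_\Gamma(\pi(x),u(x))$ shows that $g\neq0$ and $|\nabla u|\leq Cr^\mu/|g|$. Since $F$ is a subgraph, $g>0$. So in these regions it suffices to bound $g$ from below.

First let $r\geq s^\theta$. By (\ref{Off}), (\ref{Taylor}) and the interior gradient estimate for $\cL$,
$$|g-\tau_k|\leq Cs^{-\kappa}(s/r)^{1+\eps}=o(1)\qquad\text{in }Q_{3s/4}\cap\{r\geq s^\theta\}.$$
Hence $g\geq1/4$ there.

Now let $r\leq s^\theta$. Then the height $t_0$ of our point is as in Step 2, and $\Gamma$ is $s$-close in $Q_\ell(t_0)$. Put $\rho=s^{1/(1+\mu)}$ and
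$$U=\{K'\rho\leq r\leq s^\theta,\ |t-t_0|\leq\ell/2\}.$$
In $U$ we have $(\cL+\mathcal E)g=0$, with $\mathcal E$ as in (\ref{LinErr}). Consider
$$z=1-K_1(K'\rho)^\eps G-8(t-t_0)^2/\ell^2+K_2\ell^{-1/2}N .$$
Choose $K_1$ so that the second term is at most $-2$ on $\{r=K'\rho\}$. Choose $K_2$ so that the sum of the last two terms is a subsolution of $\cL$, which is possible by (\ref{GN}). The last term is $o(1)$ in $U$. For $K'$ large, (\ref{GN}) and (\ref{LinErr}) give $(\cL+\mathcal E)z>0$. So $z/g$ has no positive interior maximum. On $\partial U$ we have $z<0$, except on $\{r=s^\theta\}$, where $z/g\leq8$. Thus $z\leq8g$ in $U$. It follows that $g\geq1/16$ for $t=t_0$ and $r\geq K''\rho$, with $K''$ a fixed constant.

Finally let $r\leq K''\rho$. Translate by $t_0$ and rescale by $1/\rho$. By (\ref{Axis}) and (R), $\Gamma$ becomes smoothly close, on compact sets, to $\{\lambda=a\}\times\R$ for some $c\leq|a|\leq1$. In particular $r\geq c\rho$. The function $(1+|\nabla u|^2)^{-1/2}$ is a positive Jacobi field on $\Gamma$. We have just shown that it is at least $c\rho^{-\mu}$ where $t=t_0$ and $r=K''\rho$. Harnack's inequality along the leaf gives the same bound at our point. This proves (\ref{Grad}).

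The maximum of $|\nabla u|$ on a ball is attained on its boundary. So (\ref{Height}) and (\ref{Grad}) give
\begin{equation}\label{Grad2}
\sup_{B_R}|\nabla u|\leq CR^\mu\qquad\text{for }1\leq R\leq c\,s_{k_1}^{1/(1+\mu)}.
\end{equation}

\smallskip
\emph{Step 4: The limit.}
Let $k_1\to\infty$. By (\ref{Height}), (\ref{Grad2}) and elliptic estimates, a subsequence converges to a smooth entire solution $u$. We may assume that each $\tau_k$ converges as well. The limit satisfies $(\mathrm C_k)$ and (\ref{Axis}) for all $k\geq k_0$, together with (\ref{Height}) and (\ref{Grad2}) at all scales. Since $\beta<1+\mu$, the conditions $(\mathrm C_k)$ imply that the blow-downs of $\Gamma$ converge to $\cC\times\R$. By (\ref{Pk}), $\tau_k\to\tau_\infty\in[\frac12,\frac32]$ as $k\to\infty$.

Let $|x|\to\infty$. If $|u(x)|\geq|x|^{1/\theta}$, then (\ref{Axis}) with $t_0=u(x)$ and (\ref{Height}) give
$$\lambda(x)=\tau_\infty u(x)+o(|x|^{1+\mu}).$$
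Otherwise $|u(x)|<|x|^{1/\theta}$, and $(\mathrm C_k)$ gives $|\lambda(x)|\leq C|x|^{\beta/\theta}$. Both are $o(|x|^{1+\mu})$, so the same relation holds. Replacing $u$ by $a^{-1}u(a\,\cdot)$, with $a^\mu=\tau_\infty$, we obtain $u=\lambda+o(|x|^{1+\mu})$.

This implies the lower gradient bound for large $R$. It holds for the remaining $R\geq1$ as well, since $u$ is not constant on $B_1$ by unique continuation.
\end{proof}

\section{Applications}\label{Applications}

\subsection{Lawson Cones}

\begin{proof}[{\bf Proof of Corollary \ref{Conj}}]
Here $n=k+l+2$. By \cite[Theorem 1.3, Lemma 2.1 and Remark 2.2]{MY1}, one side of $C_{kl}=\{|x'|=|y'|\}$ contains a smooth critical hypersurface $\{|y'|=f(|x'|)\}$. The function $f$ is even and convex, and for $\xi>0$ it satisfies
$$f(\xi)>\xi,\qquad f'(\xi)<1,\qquad f(\xi)=\xi+a\xi^{-\mu}+o(\xi^{-\mu})\ \text{ as }\xi\to\infty,$$
where $a>0$ and $0<\mu<\frac{k+l-1}2$. The same holds on the other side. The exponent is the same on both sides, because it is determined by the Hessian of $\Phi$ at the normals of the cone.

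Since $f-\xi f'>0$, these hypersurfaces are transverse to the rays. Rescaling their height functions shows that $r^{-\mu}$ is a Jacobi field. After dilating the two hypersurfaces, Definition \ref{Def} holds, and Theorem \ref{Main} applies to every extension.

It remains to check that extensions exist. Let $S$ be a regularized maximum of $\Phi^2$ and $\delta(1+|\xi|^2)$, with $\delta$ small. Then $S$ is smooth and uniformly convex on $\R^n$, and it equals $\Phi^2$ outside a compact set. For $b$ large, $b$ times the gauge of the body $\{S(\xi)+\xi_{n+1}^2\leq b^2\}$ is an extension of $\Phi$.
\end{proof}

\subsection{Perturbation of the Integrand}

\begin{lem}\label{Persist}
Let $\cC$ be strictly foliated for $\Phi$, and suppose that it has no nonzero one-homogeneous Jacobi field. Then every integrand $\Phi'$ sufficiently close to $\Phi$ in $C^\infty(\mathbb S^{n-1})$ has a strictly foliated cone.
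\end{lem}

\begin{proof}
The linearized equation for the link is $L_{-1}$. This operator has index zero and is injective. So the implicit function theorem gives critical cones $\cC'$ for $\Phi'$, which converge smoothly to $\cC$ away from the origin as $\Phi'\to\Phi$.

Testing with the functions $\varphi h_*^b$ for small $|b|$ shows that the principal eigenvalue of $L_\gamma$ changes sign at $\gamma=\mu$. Hence $\cC'$ has a positive Jacobi field $\varphi'$ that is homogeneous of degree $-\mu'$, with $\mu'\to\mu$ and $\varphi'\to\varphi$.

We now perturb $H=H^+$. The argument for $H^-$ is the same. Near infinity $H$ is the graph $\{q=f\}$ of a function $f\to1$, and $\cL f=O(r^{-3-\mu})$ by (\ref{Taylor}). Comparison with $G$ gives $f=1+O(r^{-\eps})$, with the corresponding derivative bounds. It follows that the positive Jacobi field $w=|x\cdot\nu|$ on $H$ is comparable to $r^{-\mu}$.

Let $\gamma=\mu+\eps/2$. Denote by $C^{j,\alpha}_{-\gamma}$ the scale-invariant H\"older spaces of functions on $H$ that decay like $r^{-\gamma}$. We claim that the Jacobi operator
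$$L_H:C^{2,\alpha}_{-\gamma}\to C^{0,\alpha}_{-\gamma-2}$$
is invertible. The maximum principle for $v/w$ shows that a Jacobi field $v=o(w)$ vanishes. It also shows that Dirichlet problems on compact pieces of $H$ are solvable. Outside a compact set $H_0$, the function $\varphi G^{1/2}$ is a strict supersolution of size $r^{-\gamma}$. So if the right side has norm at most $1$ and the boundary values vanish, the solutions satisfy
$$|v|\leq C\big(1+\sup_{H_0}|v|\big)r^{-\gamma}.$$
If $\sup_{H_0}|v|$ were unbounded along an exhaustion, normalizing would produce a nonzero Jacobi field that is $o(w)$. This proves the claim.

Identify $\cC'$ with $\cC$ by a homogeneous diffeomorphism close to the identity. Outside a fixed large ball, take the hypersurface at spherical distance $\varphi'+\varphi(f-1)$ from $\cC'$, and join it to $H$ with a cutoff. The $\Phi'$-mean curvature of the resulting hypersurface is uniformly $O(r^{-\mu-\eps-2})$, with derivatives, and tends to zero locally. So it tends to zero in $C^{0,\alpha}_{-\gamma-2}$. The Jacobi operators of these hypersurfaces converge to $L_H$ in operator norm.

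The contraction mapping principle now gives a critical hypersurface $H'$ for $\Phi'$, close to $H$ on compact sets. Its height over $\cC'$ is $\varphi'+O(r^{-\gamma})$, uniformly and with derivatives. Since $\mu'<\gamma$, the function $x\cdot\nu$ does not vanish on $H'$. Radial projection is therefore a covering of the corresponding side of the link of $\cC'$, and it is one-to-one near infinity. So $H'$ satisfies Definition \ref{Def}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Open}}]
Choose $k,l\geq1$ with $k+l+2=n$. For the integrands of \cite{MY1}, the Jacobi operator of $C_{kl}$ is
$$a\Big(\partial_r^2+\frac{n-2}r\partial_r\Big)+\frac1{r^2}\big(b_1\Delta_{\mathbb S^k}+b_2\Delta_{\mathbb S^l}+b_3\big).$$
The constants $b_i>0$ depend only on $k$ and $l$. The constant $a$ is the second derivative of $\Phi$ at a normal of the cone in the direction of the ray. It can be given any sufficiently large value in the construction of \cite{MY1}.

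A one-homogeneous Jacobi field exists only if $(n-2)a+b_3$ is an eigenvalue of $-b_1\Delta_{\mathbb S^k}-b_2\Delta_{\mathbb S^l}$. This excludes countably many values of $a$. For any other value, let $\Psi$ be an extension of $\Phi$. Lemma \ref{Persist} and Theorem \ref{Main} apply to every integrand near $\Psi$.
\end{proof}

\section{Discussion}\label{Discussion}

Theorem \ref{Main} shows that in the presence of a strictly foliated cone, both the failure of the Bernstein theorem and the growth rate $\mu$ are determined by the restriction of $\Psi$ to horizontal normals. The values of $\Psi$ elsewhere can be prescribed freely.

We have answered Question \ref{Q} only for strictly foliated cones. The inequality $\mu<\frac{n-3}2$ is used to construct $G$, which makes the axis invisible to bounded solutions of $\cL h=0$. If the leaves approach the cone at the faster rate $n-3-\mu$, the axis can carry a source and the linear theory changes. Cones with singular links are also not covered. Neither are singular minimizers that are not cones, and for general integrands these cannot be reduced to cones by a monotonicity formula. This suggests the following question.

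\begin{quest}
Does (\ref{Eq}) have a nonlinear entire solution whenever $A_\Phi$ has a singular minimizer in $\R^n$?
\end{quest}

Our results do not bear on the other problem raised in \cite{MY1}, that of the largest possible dimension of the singular set of a minimizer. See \cite{DR} for a recent account.

\end{document}
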